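# Directed landscapes in fractional Brownian potentials and the variation of their geodesics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a one-parameter family of self-similar directed landscapes outside the KPZ class. They are the scaling limits of last passage percolation in a potential that is independent in time and fractional Brownian in space, with Hurst index $H$ in an interval $(H_0,1/2)$. The convergence holds along the full sequence, and the limit is a function of the noise.

The geodesics of these landscapes have a small-scale limit at interior points and a deterministic $(4-2H)/3$-variation.

No exact formulas are used. The main step shows that the environment around a geodesic forgets its boundary conditions at a polynomial rate.

## 1. Introduction

The directed landscape of Dauvergne, Ortmann and Virág [DOV] is a random metric on space-time with independent increments, Galilean symmetry and $1{:}2{:}3$ scaling. Dauvergne, Sarkar and Virág [DSV] found the small-scale limit of the environment around its geodesics and deduced that geodesics have $3/2$-variation.

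The directed landscape is expected to be one member of a family. Medina, Hwa, Kardar and Zhang [MHKZ] predicted that long-range spatial correlations in the noise move the exponents continuously, producing a continuum of universality classes. No exact solution is known for these classes. To our knowledge, no scaling limit has been constructed for any of them with wandering exponent below $1$.

We construct an interval of these limits by reversing the logic of [DSV]. We first control the environment around a geodesic, and then use it to prove that the limit exists.

Let $B_j$, $j\in\mathbb Z$, be independent two-sided fractional Brownian motions, with $B_j(0)=0$ and $\mathbb E(B_j(x)-B_j(y))^2=|x-y|^{2H}$. For integers $m<n$ let
$$
T(x,m;y,n)=\max\Big\{\sum_{j=m+1}^n\big[B_j(x_j)-(x_j-x_{j-1})^2\big]:\ x_m=x,\ x_n=y\Big\}.
$$
This is the variational solution of the inviscid KPZ equation with kicked forcing. Its exponents are
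$$
\xi=\frac{3}{4-2H},\qquad \chi=2\xi-1=\frac12+H\xi .
$$
The KPZ values $2/3$ and $1/3$ correspond formally to $H=-1/4$.

To couple different scales, let $W(x,J)$ be a centered Gaussian field that is additive and independent over disjoint time intervals $J$, with $W(\cdot,J)$ distributed as $|J|^{1/2}B_1$. Let $T^N$ be built from $B_j(x)=N^\chi W(N^{-\xi}x,(\frac{j-1}N,\frac jN])$. On $\mathbb R^4_\uparrow=\{(x,s;y,t):s<t\}$ set
$$
\mathcal L_N(x,s;y,t)=N^{-\chi}\Big(T^N(N^\xi x,\lfloor Ns\rfloor;N^\xi y,\lfloor Nt\rfloor)-v\,(\lfloor Nt\rfloor-\lfloor Ns\rfloor)\Big),
$$
where $v=\lim_n \mathbb ET(0,0;0,n)/n$.

**Theorem 1.1 (Fractional landscapes).** There is $H_0<1/2$ such that the following holds for $H\in(H_0,1/2)$. The constant $v$ is finite, and $\mathcal L_N$ converges in probability, uniformly on compact subsets of $\mathbb R^4_\uparrow$, to a continuous function $\mathcal L_H$ with these properties.

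1. $\mathcal L_H(\cdot,s;\cdot,t)$ is a function of $W$ on $(s,t]$. In particular $\mathcal L_H$ has independent increments.
2. For $r<s<t$, almost surely $\mathcal L_H(x,r;y,t)=\max_u[\mathcal L_H(x,r;u,s)+\mathcal L_H(u,s;y,t)]$ for all $x,y$.
3. Its law is invariant under time translation, spatial reflection, and the rescaling $\lambda^{-\chi}\mathcal L_H(\lambda^\xi x,\lambda s;\lambda^\xi y,\lambda t)$ for every $\lambda>0$.
4. For every affine function $\ell$ of slope $b$, the following field has the law of $\mathcal L_H$:
$$\mathcal L_H(x+\ell(s),s;y+\ell(t),t)+2b(y-x)+b^2(t-s)-\int_s^tW(\ell(u),du).$$
5. $\mathcal L_H(0,0;0,1)$ is not constant.

In particular $(T(0,0;0,n)-vn)/n^\chi$ has a nondegenerate limit law.

Our second result is the analogue of the main theorems of [DSV]. A **geodesic** from $(0,0)$ to $(0,1)$ is a continuous function $\pi$, vanishing at $0$ and $1$, such that $\pi(t)$ maximizes $u\mapsto\mathcal L_H(0,0;u,t)+\mathcal L_H(u,t;0,1)$ for every $t\in(0,1)$. Let $\pi_{t,\varepsilon}$ be the function $u\mapsto\varepsilon^{-\xi}\pi(t+\varepsilon u)$ on $[-1,1]$, minus its chord.

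**Theorem 1.2 (Geodesics).** Let $H\in(H_0,1/2)$. The geodesic $\pi$ exists and is almost surely unique. There are $\kappa>0$, $\nu\in(0,\infty)$ and a random function $\Gamma$ such that the following hold.

1. For $t\in(0,1)$, the law of $\pi_{t,\varepsilon}$ is within $C_t\varepsilon^\kappa$ of the law of $\Gamma$ in total variation.
2. For $[s,t]\subset(0,1)$, in $L^2$ as $\varepsilon\to0$,
$$
\sum_{u\in[s,t]\cap\varepsilon\mathbb Z}|\pi(u+\varepsilon)-\pi(u)|^{(4-2H)/3}\to\nu\,(t-s).
$$

The result falls short of the full prediction, which covers all $H>-1/4$. Our $H_0$ is not explicit and is presumably close to $1/2$.

The difficulty is the divergent counterterm $vN^{1-\chi}$. Two discretizations differ by about $N$ local terms of size $N^{-\chi}$. Convergence requires the mean of each term to be independent of the macroscopic situation, up to a relative error $o(N^{\chi-1})$. Theorem 5.1 shows that the environment around a geodesic forgets its boundary conditions at a polynomial rate. This rate does not degenerate as $H\uparrow1/2$, while $1-\chi$ tends to $0$.

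**Related work.** The exponents $\xi,\chi$ for fractional Brownian environments were established by Dembin, Elboim and Peled [DEP]. At $H=1/2$, Otto, Palmieri and Wagner [OPW] found the leading logarithmic growth of the energy. Ben Arous and Kivimae [BAK] study correlated environments in high dimension. Bakhtin and Khanin [BK] discuss conjectural renormalization fixed points for random Hamilton–Jacobi equations. Hambly and Martin [HM] obtained limits for very heavy-tailed weights, where no counterterm is needed. For short-range planar models, recent preprints of Armstrong and of Bou-Rabee, Yang and Zhang report convergence to the directed landscape; see the account in [KSZ].

Several ideas below come from elsewhere.

- Gwynne and Miller [GM] proved uniqueness of the Liouville quantum gravity metric by forcing geodesics through favorable regions, as we do.
- Coupling across scales goes back to Kesten [K]. Our induction follows the form of Harris' theorem given by Hairer and Mattingly [HaM].
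- The cancellation in Lemma 3.2 is of the kind used by Gu and Quastel [GQ]; see also [GQX].
- The compactness argument in Section 6 is that of Da Prato, Malliavin and Nualart [DMN].

## 2. Preliminaries

Throughout, $H\in[2/5,1/2]$, so $\xi\le1$ and $\chi\ge7/8$. We write $I=[-1,1]$ and use the maximum norm on $\mathbb R^2$.

The letters $C,c$ denote positive constants. The letter $K$ denotes a random variable, at least $1$, each of whose moments is bounded by a constant. These may change from line to line and may depend on auxiliary exponents such as $p$ and $\eta$. In Sections 2–5 they do not depend on $H$ or on the environment.

We use Dudley's bound, Kolmogorov's criterion and two further Gaussian facts.

- Pisier's inequality [P]: $\|F-\mathbb EF\|_p\le C_p\|\,|\nabla F|\,\|_p$.
- The Cameron–Martin bound: $\mathbb P(G+h)\ge\mathbb P(G)^2e^{-\|h\|^2}$.

### Environments

Choose $c_H$ so that $|x|^{2H}=c_H\int_0^\infty(1-e^{-x^2/r^2})r^{2H-1}dr$. Let $f\ge0$ be a nonzero step function on $(0,\infty)$. A **kick with profile $f$** is a continuous centered Gaussian process $V$ with $V(0)=0$ and
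$$
\mathbb E(V(x)-V(y))^2=c_H\int_0^\infty\big(1-e^{-(x-y)^2/r^2}\big)f(r)\,r^{2H-1}dr .
$$
Profiles add when independent kicks are added.

An **environment** is a finite family of independent kicks $V_j$, with profiles $f_j$, placed at times $t_j$ that need not be distinct. The **mass** of an interval $J$ is $\sum_{t_j\in J}\sup f_j$, and its **floor** is $\sum_{t_j\in J}\inf f_j$. The environment is **$\tau$-fine** if every subinterval $J$ has mass at most $2|J|+\tau$ and floor at least $|J|/2-\tau$.

Let $\gamma$ be an $H^1$ path on an interval $J$ with endpoint values $z=(x,y)$. Let $\ell_z$ be its chord and $\gamma^\circ=\gamma-\ell_z$. Define
$$
V(\gamma)=\sum_{t_j\in J}V_j(\gamma(t_j)),\qquad \mathcal E_J(\gamma)=\int_J|\dot\gamma^\circ|^2,\qquad A_J(\gamma)=V(\gamma)-\mathcal E_J(\gamma).
$$
Let $S_J(z)$ be the maximum of $A_J$ over paths with endpoints $z$. Maximizers are called geodesics. The **deficit** of a path is $D(\gamma)=S_J(z)-A_J(\gamma)$. Put
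$$
e_J=\mathbb ES_J(0),\qquad X_J=S_J-e_J,\qquad Y_J(z)=X_J(z)-V(\ell_z).
$$
We omit $J$ when $J=I$.

The passage value is $\Lambda_J(x,y)=S_J(x,y)-(x-y)^2/|J|$, and it satisfies the metric composition law. Replacing two paths by their maximum and minimum preserves the sum of their values $V(\gamma)-\int\dot\gamma^2$. Hence geodesics are ordered, and $\Lambda_J(x',y)-\Lambda_J(x,y)$ is monotone in $y$.

In each maximization problem below, the position of the maximizer at each kick is almost surely unique. Indeed, the maximum is convex in the noise, so it is almost surely differentiable along countably many Cameron–Martin directions, and these can be chosen to separate points.

There are three symmetries.

- **Shifts.** For a deterministic path $h$, the kicks $V^h_j(x)=V_j(x+h(t_j))-V_j(h(t_j))$ have the same law as the $V_j$. For affine $h$ we call this a *shear*. Shears show that $Y_J$ is stationary in $z$.
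- **Scaling.** Multiplying time, space and action by $\lambda,\lambda^\xi,\lambda^\chi$ multiplies masses and floors by $\lambda$. It takes $\tau$-fine environments to $\lambda\tau$-fine ones.
- **Diffusive scaling.** Multiplying time by $\lambda$ and space by $\lambda^{1/2}$ multiplies masses by $\lambda^{-H}$.

### A priori bounds

In the rest of this section the environment lives on $I$ and has mass $m\le10$. Write $[\gamma]$ for the Hölder-$1/3$ seminorm and $\|\gamma\|=\|\gamma\|_\infty+[\gamma]$.

**Lemma 2.1.** We have $\|X(0)\|_p\le C_p\sqrt m$. The geodesic with endpoints $0$ satisfies $\|\gamma\|\le K$.

*Proof.* For $s<t$, let $h$ vanish at $\pm1$ and satisfy $\dot h=(\mathbf 1_{[s,t]}-(t-s)/2)/\sqrt{t-s}$. Then $\int\dot h^2\le1$, and
$$A(\gamma)+2\int\dot\gamma\dot h=A^h(\gamma-h)+V(h)+\int\dot h^2,$$
where the superscript refers to the shifted environment. Using this for $\pm h$, every path with endpoints $z$ satisfies
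$$
\frac{2|\gamma^\circ(t)-\gamma^\circ(s)|}{\sqrt{t-s}}\le D(\gamma)+1+|X(z)|+\sum_\pm\big(|V(\pm h)|+|X^{\pm h}(z)|\big).
$$
Let $Z_n(z)$ be the maximum of the terms after $D(\gamma)$ over the dyadic intervals $[s,t]$ of generation $n$. Let $Z=\sum_n2^{-n/6}Z_n$. Chaining gives
$$
[\gamma^\circ]\le C\big(D(\gamma)+Z(z)\big). \tag{2.1}
$$
Each $X^{\pm h}$ has the law of $X$. So for $p\ge12$ we have $\|Z(0)\|_p\le C_p(1+\|X(0)\|_p)$.

The squared gradient of $X(0)$ is at most $m\|\gamma\|_\infty^{2H}$, where $\gamma$ is the geodesic. Pisier's inequality and (2.1) give
$$\|X(0)\|_p\le C_p\sqrt m\,(1+\|X(0)\|_p)^{1/2}.$$
The left side is finite because there are finitely many kicks. Both claims follow. ∎

**Lemma 2.2.** For $|z|\le\rho\le1$ we have $\|X(z)-X(0)\|_p\le C_p\rho^{1/10}$. If the environment is $\rho^{3/5}$-fine, the bound improves to $C_p\rho^{0.52}$.

*Proof.* We move one endpoint at a time, say the first from $x$ to $x'$. Put $d=\rho^{3/5}$ and $E=[-1,-1+d]$. By Lemma 2.1 and a shear, both geodesics lie in $[-d^{1/4},d^{1/4}]$ at time $-1+d$, except with probability $C_q\rho^q$ for every $q$. The exceptional event is negligible by Cauchy–Schwarz.

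Otherwise, composition and monotonicity give
$$
|\Lambda(x',y)-\Lambda(x,y)|\le\max_{u=\pm d^{1/4}}|\Lambda_E(x',u)-\Lambda_E(x,u)|.
$$
The right side has three kinds of terms.

- The parabolas contribute $C\rho d^{-3/4}=C\rho^{0.55}$.
- The chords contribute a Gaussian variable of size at most $\sqrt{\operatorname{mass}(E)}\,\rho^H$.
- The values of $Y_E$ have $L^p$ norm at most $C_pd^{H/2}\le C_p\rho^{0.12}$, by diffusive scaling and Lemma 2.1.

In the fine case $\operatorname{mass}(E)\le3d$. The chord term is then at most $C_p\rho^{0.7}$, and scaling gives $\|Y_E\|_p\le C_pd^\chi\le C_p\rho^{0.525}$. ∎

**Proposition 2.3.** Fix $\eta>0$ and $R\ge1$. For all $z$, and all paths $\gamma$ with endpoints $z$,
$$
|Y(z)|\le K(1+|z|)^\eta,\qquad[\gamma^\circ]\le CD(\gamma)+K(1+|z|)^\eta,
$$
$$
|V(\ell_z)|\le K\sqrt m\,R^H(1+|z|/R)^{H+\eta}.
$$
The moments of $K$ do not depend on $R$.

*Proof.* By Lemma 2.2 and Kolmogorov's criterion, the suprema of $|X|$ and $|Y|$ on the unit box have bounded moments. Hence so does the supremum of $Z$. Shears and a union bound over boxes, together with (2.1), give the first two estimates. The third is Dudley's bound on dyadic annuli. ∎

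By scaling, if $E$ has length $d\le2$ and mass at most $5d$, then for $\eta\le1/4$
$$
|X_E(z)|\le Kd^{1/2}(1+|z|)^{H+\eta}\qquad\text{for all }z. \tag{2.2}
$$

## 3. Geodesic basics

**Lemma 3.1.** Fix $\eta>0$. In a $\tau$-fine environment on $I$ with $\tau\le1$, every geodesic with endpoints $z$ satisfies
$$|\gamma(t)-\gamma(s)|\le K(1+|z|)^C\max(|t-s|,\tau)^{\xi-\eta}.$$

*Proof.* Apply Proposition 2.3, rescaled, to all dyadic intervals $E$ with $|E|\ge\tau$, and take a union bound. On each such $E$, the geodesic is within $K(1+|z|)^C|E|^{\xi-\eta}$ of its chord. Summing the changes of slope over the ancestors of $E$ bounds the slope of that chord by $K(1+|z|)^C|E|^{\xi-\eta-1}$. ∎

**Lemma 3.2 (Coalescence).** For every $\epsilon>0$ there are $\rho,\tau>0$ such that the following holds with probability at least $1-\epsilon$ in every $\tau$-fine environment. On $[-\rho,\rho]^2$, the function $\Lambda(x,y)$ is the sum of a function of $x$ and a function of $y$.

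*Proof.* Let $\gamma^u$ be the geodesic with endpoints $(u,u)$, and let $2g_j(x)=\mathbb EV_j(x)^2$. We claim that
$$
\mathbb E\big(S(x,x)-S(0,0)\big)^2\ge2\int_0^x\mathbb E\sum_jg_j'\big(\gamma^u(t_j)-\gamma^0(t_j)\big)\,du, \tag{3.1}
$$
with the convention $g_j'(0)=0$.

First suppose that the profiles vanish near $r=0$. Then the kicks are smooth and each $g'_j$ is bounded. Take a finite set of paths with endpoints $0$, and put
$$F(u)=\theta\log\sum_\gamma e^{A(\gamma+u)/\theta}.$$
Let $p_u$ be the corresponding Gibbs measure, so that $F'(u)=\sum_\gamma p_u(\gamma)\sum_jV_j'(\gamma(t_j)+u)$.

Apply Gaussian integration by parts to $\mathbb E[(F(u)-F(0))F'(u)]$. Every term involving two samples from $p_u$ vanishes, because $g_j'$ is odd. What remains is
$$
\mathbb E\sum_{\gamma,\tilde\gamma}p_u(\gamma)p_0(\tilde\gamma)\sum_jg_j'\big(\gamma(t_j)+u-\tilde\gamma(t_j)\big).
$$
Integrate over $u$, let $\theta\to0$, and let the set of paths increase to a dense set. This gives equality in (3.1).

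For general profiles, cut them off below $r=\varepsilon$ and let $\varepsilon\to0$. The geodesics converge by uniqueness, and their values converge in $L^2$. All terms on the right are nonnegative because geodesics are ordered. Fatou's lemma gives (3.1).

For $0<d\le b$ with $b\ge1$, we have $g_j'(d)\ge(\inf f_j)Hd^{2H-1}\ge c\inf f_j/b$. So if $\gamma^u$ and $\gamma^0$ never meet and stay within distance $b$, the sum in (3.1) is at least $c/b$.

For $\tau\le x^{3/5}$, Lemma 2.2 bounds the left side of (3.1) by $Cx^{1.04}$. Hence for some $u\in[x/2,x]$, the probability that $\gamma^u$ and $\gamma^0$ do not meet is at most $Cbx^{0.04}+C/b$. Choose $b$ large and then $x$ small.

If the two geodesics meet, then by ordering every pair of endpoints in $[0,u]^2$ has a geodesic through the meeting point. So $\Lambda$ splits on that square. Translate by $u/2$ and take $\rho=x/4$. ∎

## 4. Boundary data and localization

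Put $\beta=H+1/100$ and $a=1/20$. In this section environments are $\tau$-fine with $\tau\le1/8$.

**Boundary data** is an upper semicontinuous function $\Phi:\mathbb R^2\to[-\infty,\infty)$ with a finite, attained maximum. Its **center** $z_0$ is its lexicographically first maximizer. Its **radius** $R(\Phi)$ is the least $R\ge1$ such that
$$
\Phi(z)-\Phi(z_0)\le R^H\big(1-(|z-z_0|/R)^\beta\big)\qquad\text{for all }z.
$$
The right side increases with $R$. We only consider data of finite radius. A **$\Phi$-geodesic** maximizes $\Phi(z)+A(\gamma)$ over all paths, where $z$ denotes the endpoints of $\gamma$. The **narrow wedge** is $0$ at the origin and $-\infty$ elsewhere.

Since $x\mapsto x^\beta$ is subadditive, for $b\ge1$,
$$
\Phi(z)-\max\Phi\le R^H\big(b-b^{-1}(|z|/R)^\beta\big)\ \ \forall z\quad\Longrightarrow\quad R(\Phi)\le(2b)^{100}R. \tag{4.1}
$$

Suppose $\Phi$ has center $0$, radius at most $R$, and $\Phi(0)=0$. Proposition 2.3 with $\eta<1/100$ gives, for all paths,
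$$
\Phi(z)+A(\gamma)-e\le KR^H-cR^H(\|\gamma\|/R)^\beta. \tag{4.2}
$$
Here $K$ does not depend on $\Phi$. The maximum of the left side is at least $X(0)\ge-K$. So any path with $\|\gamma\|\ge KR$ falls short of the maximum by at least $R^H+cR^H(\|\gamma\|/R)^\beta$. These statements remain true if some kicks are deleted.

For an interval $J\subset I$, let $A^*$ be the action with the kicks in $J$ deleted. Let $\Phi_J(w)$ be the supremum of $\Phi(z)+A^*(\gamma)$ over paths taking the values $w$ at the ends of $J$. Then $\Phi_J$ is independent of the kicks in $J$, and a $\Phi$-geodesic restricts to a $\Phi_J$-geodesic on $J$. If $|J|=2d$, scaling $J$ to $I$ turns $\Phi_J$ into the **induced data**
$$\widehat\Phi_J(z)=d^{-\chi}\Phi_J(d^\xi z).$$

**Lemma 4.1.** We have $R(\widehat\Phi_J)\le KR(\Phi)/d$. This remains true, with $K$ depending on $\|\Psi\|_\infty$, if we add to the action a bounded continuous function $\Psi$ of finitely many positions outside $J$.

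*Proof.* By a shear we may assume that the center is $0$. Then (4.2) for $A^*$ and (4.1) give $R(\Phi_J)\le KR(\Phi)$. Since $\chi=1/2+H\xi$ and $d\le1$, scaling multiplies the radius by at most $d^{-\xi}$. ∎

The next lemma shows that large radii typically shrink.

**Lemma 4.2.** There are $\delta\in(0,1/16]$, $\lambda<1$ and $C$ such that, for $J=[-\delta,\delta]$,
$$\mathbb ER(\widehat\Phi_J)^a\le\lambda R(\Phi)^a+C.$$

*Proof.* Write $R=R(\Phi)$ and assume that the center is $0$. We show that for small $\delta$ and $R\ge R_*(\delta)$,
$$
\mathbb P\big(R(\widehat\Phi_J)>R/2\big)\le C\delta^{1/4}. \tag{4.3}
$$
By Lemma 4.1 and Cauchy–Schwarz, this gives $\mathbb ER(\widehat\Phi_J)^a\le(2^{-a}+C\delta^{1/8-a})R^a$, which suffices for small $\delta$. Lemma 4.1 also covers $R\le R_*(\delta)$.

Let $w_0$ be the center of $\Phi_J$, and put $y=\delta^\xi R/2$. If $R(\widehat\Phi_J)>R/2$, there is a $w$ with $r=|w-w_0|\ge y$ and
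$$
\Phi_J(w_0)-\Phi_J(w)<\delta^{1/2}r^H(r/y)^{1/100}. \tag{4.4}
$$
Put $b=\delta^{-1/100}$. We may assume that the variables $K$ of Proposition 2.3 and (4.2), for $A^*$, are at most $b$, since this fails with probability at most $C\delta$. Then (4.2) rules out $r\ge2bR$. So the right side of (4.4) is at most $\delta^{2/5}r^H\le R^H$.

Consider optimal paths for $w_0$ and for $w$. By (4.2), their endpoints $z,z'$ lie in $Q=\{|z|\le bR\}$. By Proposition 2.3, they are within $CR^H\le y/10$ of their chords, so $|z-z'|\ge r/2$. Moreover $|Y^*|\le R^{1/100}$ on $Q$ for large $R$. Therefore both $z$ and $z'$ are within $2\delta^{2/5}r^H$ of the maximum over $Q$ of
$$F(z)=\Phi(z)+V^*(\ell_z).$$

So for one of $O(\log\delta^{-1})$ dyadic values $u\in[y/4,bR]$, the following event $\mathcal A_u$ occurs: two points of $Q$ at distance at least $u$ are both within $g=8\delta^{2/5}u^H$ of $\max_QF$.

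Let $G(z)$ be the part of $V^*(\ell_z)$ coming from the profiles $f_j\mathbf 1_{(u,2u]}$, and let $G'$ be an independent copy. Dudley's bound gives $\mathbb E\max_QG\le Cu^H\sqrt{\log\delta^{-1}}$. Since $F+sG'$ has the law of $F+(\sqrt{1+s^2}-1)G$,
$$
\mathbb E\max_Q(F+sG')-\mathbb E\max_QF\le Cs^2u^H\sqrt{\log\delta^{-1}}.
$$

Two chords with $|z-z'|\ge u$ are at distance at least $u/2$ on $[1/2,1]$ or on $[-1,-1/2]$. The floor condition then gives $\mathbb E(G'(z)-G'(z'))^2\ge cu^{2H}$. Given $F$, the expected gain from adding $sG'$ is always nonnegative, and on $\mathcal A_u$ it is at least $csu^H-g$.

Taking $s=2g/(cu^H)$ yields $\mathbb P(\mathcal A_u)\le C\delta^{2/5}\sqrt{\log\delta^{-1}}$. Summing over $u$ proves (4.3). ∎

## 5. Environment around a geodesic

**Theorem 5.1 (Regeneration).** There are $\kappa\in(0,1/2]$ and $C$, independent of $H\in[2/5,1/2]$, with the following property. Let the environment on $I$ be $\tau$-fine, let $\tau\le\varepsilon\le1/2$, and let $\Phi,\Phi'$ be boundary data.

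1. Two copies $V,V'$ of the environment can be coupled so that the following holds outside an event of probability $C\varepsilon^\kappa(R(\Phi)^a+R(\Phi')^a)$. On $[-\varepsilon,\varepsilon]$, the kicks $V'$ with their $\Phi'$-geodesic are obtained from the kicks $V$ with their $\Phi$-geodesic by a shear.
2. Resampling the kicks in $[-\varepsilon,\varepsilon]$ changes the set of endpoints of $\Phi$-geodesics with probability at most $C\varepsilon^\kappa R(\Phi)^a$.

Fix $\delta$ as in Lemma 4.2 and let $J=[-\delta,\delta]$. We first build a bottleneck outside $J$.

The **buffers** are $[-3/4,-1/2]$ and $[1/2,3/4]$. Put $c_t=0$ for $t=\pm3/4$ and $c_t=1$ for $t=\pm1/2$. A path **passes the gates** if $|\gamma(t)-c_t|\le\rho$ at these four times. Using Lemma 3.2, scaling and a shear, we choose $\rho\le1/4$ so that for small $\tau$ the following has probability at least $4/5$: the passage values across both buffers split as sums on their gates.

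Let $\Phi^{\rm in}$ and $\Phi^{\rm out}$ be defined like $\Phi_J$, using respectively the paths that pass the gates and the paths that do not.

**Lemma 5.2.** For every $R_0$ there is $\Theta\ge1$ with the following property. For every $M\ge1$ there are $c_M,\tau_M>0$ such that every $\tau_M$-fine environment has an event $\mathcal B$, determined by the kicks outside $J$, with $\mathbb P(\mathcal B)\ge c_M$. On $\mathcal B$, every $\Phi$ with center $0$ and radius at most $R_0$ satisfies:

(a) After subtracting a common constant, $\max\Phi^{\rm in}\ge0$ and
$$\Phi^{\rm in}(w)\le\Theta-|w|^\beta/\Theta,\qquad\Phi^{\rm out}(w)\le\Theta-M-|w|^\beta/\Theta.$$

(b) Up to an additive constant, $\Phi^{\rm in}$ does not depend on $\Phi$. Among paths that pass the gates, the set of optimal endpoints does not depend on the kicks in $J$.

*Proof.* Normalize $\Phi(0)=0$. Let $\gamma_*$ maximize $A^*$ among paths with endpoints $0$ that equal $c_t$ at the four gate times. We claim that $A^*(\gamma_*)\ge e^*-K$. Indeed, split a geodesic at the gate times and apply (2.2) to the five pieces. This shows that $e^*$ exceeds the sum of their means by at most $C$, and the claim follows from (2.2) again.

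So for a constant $b=b(R_0)$, the following event $\mathcal G$ has probability at least $1/2$:

- both buffers split;
- $A^*(\gamma_*)\ge e^*-b$;
- $\Phi(z)+A^*(\gamma)-e^*\le b-\|\gamma\|^\beta/b$ for all paths and all $\Phi$ as in the statement.

The last condition comes from (4.2). On $\mathcal G$ we have $\|\gamma_*\|^\beta\le2b^2$.

Take a smooth bump $0\le\varphi\le1$ that equals $1$ on $[-\rho/4,\rho/4]$ and vanishes outside $[-\rho/2,\rho/2]$. Next to each gate time $t$, and outside the buffer, take an interval of length $\zeta$. Add $Mp_j\varphi(\cdot-c_t)$ to each kick in this interval, where the weights $p_j$ are proportional to $\inf f_j$ and sum to $1$. Additive constants in the kicks play no role.

For $\tau\le\zeta/4$, the floor condition shows that this shift $h$ has squared Cameron–Martin norm at most $CM^2/\zeta$. Let $\mathcal B=\mathcal G+h$. Its probability is bounded below in terms of $M$ and $\zeta$.

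The shift gives each path a bonus between $0$ and $4M$. Choose $\zeta$ so that paths with $\|\gamma\|^\beta\le2b^2+2bM$ move by less than $\rho/4$ in time $\zeta$. Then $\gamma_*$ gains $4M$. A path that misses a gate either gains at most $3M$ or has $\|\gamma\|^\beta>2bM$. Subtracting $e^*+4M-b$ gives (a) with $\Theta=2b$.

The shift does not affect the buffers, so they still split. For paths that pass the gates, the optimization on $|t|\ge3/4$ therefore separates from the optimization on $|t|\le1/2$. Only the first involves $\Phi$, and only the second involves $J$. This gives (b). ∎

Next we show that a bottleneck usually survives the noise inside it. Let $I_j=[-\delta^j,\delta^j]$, and fix $n\ge1$ with $\tau\le\delta^n$. For $j<n$, **layer** $j$ is $I_j\setminus I_{j+1}$, and its two components are its **cells**. Layer $n$ has the single cell $I_n$. A layer $j\ge1$ is **calm** if each of its cells $E$ satisfies
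$$
|X_E(z)|\le\frac{2^{-j}}{16\Theta}(M+|z|^\beta)\qquad\text{for all }z.
$$
Apply (2.2) with $\eta<1/100$. Since $\delta\le1/16$, for every $p$,
$$
\mathbb P(\text{layer }j\text{ is not calm})\le C_p(\delta^j/M)^p. \tag{5.1}
$$

**Lemma 5.3.** Let $M>3\Theta$. If $\mathcal B$ occurs and layers $1,\dots,n$ are calm, then for every $\Phi$ as in Lemma 5.2, all $\Phi$-geodesics pass the gates.

*Proof.* By composition, $S_J(w)-\sum_Ee_E$ is the maximum of $\sum_EX_E(z_E)-\mathcal E_J(\bar\gamma)$. Here $\bar\gamma$ ranges over paths with endpoints $w$ that are affine on each cell, and $z_E$ denotes the endpoints of $\bar\gamma$ on $E$.

Since $|z_E|^\beta\le|w|^\beta+1+\mathcal E_J(\bar\gamma)$, calmness gives
$$\Big|S_J(w)-\sum_Ee_E\Big|\le\frac{M+|w|^\beta}{4\Theta}.$$
By Lemma 5.2(a), up to a common constant, paths that miss a gate score at most $\Theta-3M/4$. Some path that passes the gates scores at least $-M/4-\Theta/4$, which is larger. ∎

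*Proof of Theorem 5.1.* Let $C_0$ be the constant in Lemma 4.2. Set $U_0=4C_0/(1-\lambda)+2$ and $R_0=U_0^{1/a}$. We choose $M$ below. Let $n$ be the largest integer with $\tau_M\delta^n\ge\varepsilon$, where we may assume $\tau_M\le1/8$. If $n<1$ the claims are trivial. Every $I_k$ with $k\le n$ is $\tau_M$-fine after scaling.

*The coupling.* We reveal the layers from the outside in, starting at level $0$. At level $k<n$ we have two induced boundary data for $I_k$. Let $U$ be the sum of the $a$-th powers of their radii. Shear each copy so that its data has center $0$, and use the same kicks in layer $k$ for the two sheared copies.

- If $U\ge U_0$, or if the event $\mathcal B$ fails for this layer, restart at level $k+1$.
- Otherwise begin an *attempt*. Keep the shears fixed and keep using the same kicks in both copies. If layer $k+j$ is the first that is not calm, in the scale of $I_k$, restart at level $k+j+1$. If all remaining layers are calm, declare success.

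Restarting at level $n$ or beyond counts as failure. Each shear depends only on earlier layers, so both copies have the correct law.

On success, Lemmas 5.2(b) and 5.3 show that the sheared geodesics agree on $I_{k+1}\supset[-\varepsilon,\varepsilon]$.

*The failure probability.* We prove by downward induction that, from level $k$, it is at most $\theta^{n-k}(1+\vartheta U)$, for constants $\vartheta\in(0,1)$ and $\theta\in[1/2,1)$. This is clear for $k\ge n$.

If $U\ge U_0$, Lemma 4.2 bounds the failure probability by
$$\theta^{n-k-1}\big(1+\vartheta(\lambda U+2C_0)\big)\le\theta^{n-k-1}\big(1+\tfrac{1+\lambda}2\vartheta U\big).$$
For each $\vartheta>0$, this has the required form when $\theta$ is close enough to $1$.

Now let $U<U_0$. On $\mathcal B$, Lemma 5.2(a) and (4.1) bound the radii at level $k+1$ by a constant *independent of $M$*. Let $U'$ be the value of $U$ at level $k+j+1$, taken to be $0$ beyond level $n$. Lemma 4.1, Cauchy–Schwarz and (5.1) give
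$$\mathbb E\big[1+U';\ \text{layer }k+j\text{ is not calm}\ \big|\ \mathcal B\big]\le C\delta^j/M.$$
The failure probability is therefore at most
$$
\theta^{n-k-1}\Big[1-\mathbb P(\mathcal B)+\vartheta(U_0+2C_0)+\mathbb P(\mathcal B)\sum_{j\ge1}\theta^{-j}\frac{C\delta^j}M\Big].
$$
Choose $M>3\Theta$ so that the sum is at most $1/2$ for all $\theta\ge1/2$. Then choose $\vartheta$ so that the bracket is at most $1-c_M/4$. Finally take $\theta$ close enough to $1$. This completes the induction and proves part 1.

For part 2, take $\Phi'=\Phi$, and run the procedure before and after resampling. Only layer $n$ changes. If both runs succeed, they succeed in the same attempt, begun at some level $k$. By Lemmas 5.2(b) and 5.3, the optimal endpoints on $I_k$ are the same in both runs. Hence so are the optimal endpoints on $I$. ∎

## 6. Construction of the landscape

From now on constants may depend on $H$ and on the fixed times and endpoints. Let $V^N$ be the environment with kicks $W(\cdot,(\frac{j-1}N,\frac jN])$ at times $j/N$. These kicks have the constant profile $1/N$. On $[s,t]$ we use the kicks in $(s,t]$, and we write $A^N,X^N,e^N$ for the corresponding quantities.

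Fix $[s,t]$ and endpoints $z$. Let $\Psi$ be a bounded continuous function of the positions of a path at finitely many times $s_i$. Put
$$
m_N(\Psi)=\mathbb E\max(A^N+\Psi)-\mathbb E\max A^N,
$$
where both maxima are over paths with endpoints $z$.

**Proposition 6.1.** There is $H_0\in[2/5,1/2)$ such that, for $H\in(H_0,1/2)$, the sequence $m_N(\Psi)$ converges for every $\Psi$.

*Proof.* It suffices to show that $|m_N-m_{N'}|\le CN^{-c}$ for $N\le N'\le2N$.

Write $V^N$ as the sum of two independent halves, each with profile $1/(2N)$. We move the halves to the mesh $1/N'$ one at a time. Split the moving half into a smooth part, from $r>r_0$, and a rough part, from $r\le r_0$, where
$$r_0=N^{-1+\kappa/2}.$$
All intermediate environments below are $C/N$-fine, because the half that is not moving supplies the floor.

Maximizers have deficit at most $2\|\Psi\|_\infty$ and are geodesics between consecutive times $s_i$. By Proposition 2.3 and Lemma 3.1, they are bounded by $K$ and move by at most $KN^{\eta-\xi}$ in time $1/N$. Here $\eta>0$ is arbitrarily small. We ignore events whose probability is smaller than every power of $N$.

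*The smooth part.* Couple its two discretizations through one sheet. The common refinement of the meshes has $O(N)$ intervals. On each of them, the spatial derivative of the smooth part is at most $KN^{\eta-1/2}r_0^{H-1}$ for $|x|\le N$. Changing the mesh moves the time at which this part is evaluated by at most $1/N$. Unmatched intervals at the two ends contribute $KN^{-1/2}$.

Evaluating both actions on both maximizers, each expected maximum changes by at most
$$
CN^{2\eta+1/2-\xi}\,r_0^{H-1}+CN^{-1/2}. \tag{6.1}
$$

*The rough part.* A rough kick is, up to an additive constant, a centered stationary field. This stationary version is recovered from the kick by subtracting its spatial average. We use these versions, which does not change expected maxima. Their standard deviation is at most $C\sigma$, where $\sigma=N^{-1/2}r_0^H$.

Let $G,G'$ be independent rough parts on the two meshes, and interpolate by $G\cos\phi+G'\sin\phi$. The $\phi$-derivative of an expected maximum is
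$$\mathbb E\big[-G(\gamma)\sin\phi+G'(\gamma)\cos\phi\big],$$
where $\gamma$ is the maximizer. This is a sum of $O(N)$ terms, each a bounded multiple of some $\mathbb EG_j(\gamma(t_j))$.

We may truncate each $G_j(\gamma(t_j))$ at $\pm\sigma N^\eta$. For $0<\phi<\pi/2$ it is a shear-invariant function of the kick and the path.

Put $d=N^{-\kappa/2}$. Only $O(Nd)$ kicks lie within $2d$ of $s$, $t$ or one of the $s_i$. For any other kick, condition on the noise outside $[t_j-d,t_j+d]$. By Lemma 4.1, the induced data has radius at most $K/d$, both with and without $\Psi$.

Apply Theorem 5.1(1) with $\varepsilon=C/(Nd)$, comparing each of the two data with the narrow wedge. The two values of $\mathbb EG_j(\gamma(t_j))$ differ by at most
$$C\sigma N^\eta(Nd)^{-\kappa}d^{-a}\le C\sigma N^{\eta-\kappa/2}.$$
Summing over $j$ and integrating over $\phi$, the rough part changes $m_N(\Psi)$ by at most
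$$
CN^{\eta+1/2-\kappa/2}\,r_0^H. \tag{6.2}
$$

At $H=1/2$ and $\eta=0$, the first term of (6.1) and the bound (6.2) both equal $CN^{-\kappa/4}$. Since $\kappa$ does not depend on $H$, both exponents stay negative for $H$ near $1/2$ and small $\eta$. ∎

From now on $H\in(H_0,1/2)$.

**Proposition 6.2.** For fixed $s<t$ and $z$, the variables $X^N=X^N_{[s,t]}(z)$ converge in every $L^p$.

*Proof.* All moments are bounded, so it suffices to prove weak convergence and precompactness in $L^2$.

*Weak convergence.* Exponentials of finite sums $\sum c_iW(x_i,J_i)$ span a dense subspace of $L^2$. By the Cameron–Martin formula, testing $X^N$ against such an exponential amounts to computing its mean after adding to the noise the potential
$$
U(x,u)=\tfrac12\sum_ic_i\mathbf 1_{J_i}(u)\big(|x|^{2H}+|x_i|^{2H}-|x-x_i|^{2H}\big).
$$
This potential is bounded and uniformly Hölder in $x$.

Split $[s,t]$ into $k$ equal parts, and let $\Psi_k(\gamma)=\sum_{i}\int_{s_{i-1}}^{s_i}U(\gamma(s_i),u)\,du$. The maximizers for both perturbations have bounded deficit, so they are Hölder-$1/3$ with constant $K$. The perturbed mean is therefore within $C(k^{-c}+N^{-c})$ of $m_N(\Psi_k)$. By Proposition 6.1 it converges.

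*Precompactness.* Let $\mathcal F_k$ be generated by the values $W(x,J)$, where $x$ and the ends of $J$ lie in $2^{-k}\mathbb Z\cap[-k,k]$. The gradient of $X^N$ represents integration of $W$ along a step-function version $\gamma_N$ of the geodesic. Let $\gamma^{(k)}$ be the closest step function with values and jump times in this grid. The conditional Poincaré inequality gives
$$
\mathbb E\operatorname{Var}(X^N\mid\mathcal F_k)\le\mathbb E\int|\gamma_N-\gamma^{(k)}|^{2H}+o(1),
$$
where the $o(1)$ accounts for the two ends. By the Hölder bound, this tends to $0$ as $k,N\to\infty$.

For fixed $k$, the variables $\mathbb E[X^N\mid\mathcal F_k]$ are bounded in a finite-dimensional Gaussian Sobolev space. That space embeds compactly in $L^2$. ∎

*Proof of Theorem 1.1.* We first prove equicontinuity. Lemma 2.2 handles the space variables.

For time, let $t'=t+d$ with $d\ge1/N$. Let $u$ be the position at time $t$ of the geodesic from $(x,s)$ to $(y,t')$, so that $|u-y|\le Kd^{1/3}$. By composition,
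$$
X^N_{[t,t']}(y,y)\le\Lambda^N_{[s,t']}(x,y)-\Lambda^N_{[s,t]}(x,y)-e^N_{[t,t']}\le\Lambda^N_{[s,t]}(x,u)-\Lambda^N_{[s,t]}(x,y)+X^N_{[t,t']}(u,y).
$$
By (2.2) and spatial Hölder continuity, both ends have $L^p$ norm at most $C_pd^c$. After centering,
$$\|X^N_{[s,t']}(z)-X^N_{[s,t]}(z)\|_p\le C_pd^c.$$
For $d<1/N$, compare both times with $t+2/N$ to get the bound $C_pN^{-c}$. The starting time is handled in the same way.

Kolmogorov's criterion on lattice times and Proposition 6.2 now show that $X^N$, with rounded times, converges in probability, uniformly on compact sets. The limit $X^\infty$ is continuous.

Next we identify the centering. Let $e(n)=\mathbb ET(0,0;0,n)$. By scaling and composition,
$$
N^{-\chi}\big(e(2N)-2e(N)\big)=\mathbb E\max_u\big[X^N_{[0,1]}(0,u)+X^N_{[1,2]}(u,0)-2u^2\big].
$$
The right side converges to some $c_*$, by (2.2) and the convergence just proved. The sequence $e(n)$ is superadditive, so $v$ exists. Since $\chi<1$,
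$$
vN-e(N)=\sum_{k\ge0}\frac{e(2^{k+1}N)-2e(2^kN)}{2^{k+1}}=\Big(\frac{c_*}{2-2^\chi}+o(1)\Big)N^\chi .
$$
So $v$ is finite, and $\mathcal L_N$ converges to
$$
\mathcal L_H(x,s;y,t)=X^\infty_{[s,t]}(x,y)-\frac{(x-y)^2}{t-s}-\frac{c_*(t-s)^\chi}{2-2^\chi}.
$$

Property 1 is immediate. Property 2 passes to the limit because maximizers are tight, by Proposition 2.3. Reflection and property 4 follow from the corresponding symmetries of the kicks.

Rational time translations preserve the prelimit along suitable multiples of $N$. Rational rescalings map $\mathcal L_N$ to $\mathcal L_{\lambda N}$ in law. Convergence along the full sequence and continuity then give property 3.

For property 5, add the potential $U(x)=\frac12(|x|^{2H}+1-|x-1|^{2H})$ on the time interval $[0,1]$. This is a Cameron–Martin shift, and $U(x)>0$ for $x\ne0$. It raises the mean of $\mathcal L_H(0,0;0,1)$ by at least $\mathbb E\int_0^1U(\pi(t))\,dt$. This is positive because $\pi\not\equiv0$ with positive probability, as Section 7 shows without using property 5. The mean of a constant could not change under such a shift. ∎

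## 7. Variations

*Proof of Theorem 1.2.*

**Existence and uniqueness.** Shift the kicks by a tent function with apex at time $t$, and pass to the limit. This gives
$$
\mathbb E\max_u\big[\mathcal L_H(0,0;u,t)+\mathcal L_H(u,t;0,1)+\theta u\big]=\mathbb E\mathcal L_H(0,0;0,1)+\tfrac14\theta^2t(1-t).
$$
The maximum is convex in $\theta$ and its mean is differentiable. So the maximizer at $\theta=0$ is almost surely unique for each fixed $t$.

The prelimiting geodesics $\pi^N$ are tight by Lemma 2.1. Hence they converge uniformly, in probability, to the unique geodesic $\pi$.

**The local limit.** Consider the data induced for $\pi^N$ on $[t-r,t+r]$. Apply Lemma 4.1 once and then iterate Lemma 4.2. For $C/N\le r\le\min(t,1-t)$, the radius $R_{t,r}$ of this data satisfies
$$
\mathbb ER_{t,r}^a\le C_t, \tag{7.1}
$$
where $C_t$ is locally bounded on $(0,1)$.

Let $\mu_\varepsilon$ be the law of the rescaled window $[-\varepsilon,\varepsilon]$, minus its chord, of the $\mathcal L_H$-geodesic from $(0,-1)$ to $(0,1)$. Apply Theorem 5.1(1) on $[t-r,t+r]$, comparing with the narrow wedge, and let $N\to\infty$. Total variation distance is lower semicontinuous, so
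$$d_{TV}(\pi_{t,\varepsilon},\mu_{\varepsilon/r})\le C_t(\varepsilon/r)^\kappa.$$
The same argument on $[-1,1]$ gives $d_{TV}(\mu_{\varepsilon'},\mu_\varepsilon)\le C\varepsilon^\kappa$ for $\varepsilon'\le\varepsilon$. So $\mu_\varepsilon$ converges to the law of some $\Gamma$, and part 1 follows.

The limit $\Gamma$ is not identically zero. By (7.1), we can choose $R_0$ so that $R_{t,\varepsilon}\le R_0$ with probability at least $1/2$. By Lemmas 5.2 and 5.3 with $n=1$, and (5.1), the rescaled geodesic then passes the gates, after a shear, with probability bounded below. Passing the gates implies
$$\gamma(\tfrac12)+\gamma(-\tfrac12)-\gamma(\tfrac34)-\gamma(-\tfrac34)\ge1.$$
This condition is closed and invariant under shears, so $\Gamma$ satisfies it with positive probability.

**Asymptotic independence.** Let $s\ne t$, and let $O_s,O_t$ be bounded continuous functions of $\pi^N_{s,\varepsilon}$ and $\pi^N_{t,\varepsilon}$. Resample the kicks in $J=[t-\sqrt\varepsilon,t+\sqrt\varepsilon]$.

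Apply Theorem 5.1(2) on a fixed interval around $t$ that excludes $s$. It shows that resampling changes $O_s$ with probability $O(\varepsilon^{\kappa/2})$. Given the kicks outside $J$, the resampled $O_s$ is independent of $O_t$. By Theorem 5.1(1) and (7.1), the conditional mean of $O_t$ is within $O(\varepsilon^{\kappa/2})$ of a constant in $L^1$.

Thus $\operatorname{Cov}(O_s,O_t)=O(\varepsilon^{\kappa/2})$, uniformly in large $N$. The same bound holds for $\pi$.

**Moments.** For data of radius $R$, Proposition 2.3 and (4.2) give $[\gamma^\circ]\le KR^\eta$ for every $\eta>0$. Taking $\eta=a/q$ in (7.1) shows that $\|\pi_{t,\varepsilon}\|_\infty$ is bounded in $L^q$ for every $q$. The bound is uniform in $\varepsilon$ and locally uniform in $t$.

**The variation.** Put
$$\Delta_\varepsilon(t)=\varepsilon^{-\xi}\big(\pi(t+\varepsilon)-\pi(t)\big),\qquad Q_\varepsilon(t)=\varepsilon^{-\xi}\big(\pi(t+2\varepsilon)-2\pi(t+\varepsilon)+\pi(t)\big).$$
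Then
$$
\Delta_\varepsilon(t)=-\sum_{k<m}2^{-1-k(1-\xi)}Q_{2^k\varepsilon}(t)+2^{-m(1-\xi)}\Delta_{2^m\varepsilon}(t).
$$
Choose $m$ so that $2^m\varepsilon$ is a small constant. The variables $Q$ are bounded in every $L^q$, and $\xi<1$. So $\Delta_\varepsilon(t)$ is bounded in every $L^q$. It is also approximated, uniformly in $\varepsilon$, by the first few terms of the sum, and these are linear functions of a window $\pi_{t,C\varepsilon}$.

Consequently $\Delta_\varepsilon(t)$ converges in law to a variable $\Delta$ whose law does not depend on $t$. The increments at distinct times are asymptotically independent. Both statements hold locally uniformly in the times.

Let $\nu=\mathbb E|\Delta|^{1/\xi}$. If $\nu$ were zero, all increments of $\pi_{t,\varepsilon}$ would tend to zero in probability, contradicting $\Gamma\not\equiv0$. So $\nu\in(0,\infty)$.

Since $1/\xi=(4-2H)/3$, the sum in part 2 equals $\varepsilon\sum_u|\Delta_\varepsilon(u)|^{1/\xi}$. By bounded convergence, its mean tends to $\nu(t-s)$ and its second moment tends to $\nu^2(t-s)^2$. ∎

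## 8. Open problems

**Problem 1.** Prove Theorem 1.1 for all $H\in(0,1/2)$. We expect the rate in Theorem 5.1 to be governed by near-ties between competing paths, which suggests the exponent $\chi$. This exceeds $1-\chi$ exactly when $H>0$.

**Problem 2.** Construct $\mathcal L_H$ for $-1/4<H\le0$, where we do not expect it to be a function of the noise. Does it converge to the directed landscape, after normalization, as $H\downarrow-1/4$?

**Problem 3.** Extend the construction to higher dimensions. The ordering of geodesics enters only through Lemmas 2.2 and 3.2.

**Problem 4.** Show that non-Gaussian potentials with the same large-scale covariance also converge to $\mathcal L_H$.
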